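\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}{Conjecture}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}

\title{Proof of the generalised Faudree--Lehel conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{irregularity strength} $s(G)$ of a graph $G$ is the least $k$ for which the edges can be labelled from $\{1,\ldots,k\}$ so that the sums of labels at the vertices are all different. Faudree and Lehel (1987) conjectured that $s(G)\leq n/d+O(1)$ for $d$-regular graphs with $n$ vertices. The generalised form of their conjecture asserts that $s(G)\leq n/\delta+O(1)$ for every graph with minimum degree $\delta\geq1$ and no isolated edge; Przyby\l o and Wei (2023) established this when $\delta\geq n^{0.8+\varepsilon}$. We prove the generalised conjecture for all graphs, by making exact corrections to a random labelling. It follows that the total vertex irregularity strength is at most $n/(\delta+1)+O(1)$. Both bounds are best possible apart from the additive constant.
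\end{abstract}

\section{Introduction}
Let $G$ be a graph with $n$ vertices, give each edge a positive integer label, and write $S_v$ for the total of the labels at the vertex $v$. If these $n$ sums are all different, the labelling is \emph{irregular}. The \emph{irregularity strength} $s(G)$, due to Chartrand, Jacobson, Lehel, Oellermann, Ruiz and Saba \cite{CJ}, is the least $k$ such that some irregular labelling uses only labels from $\{1,\ldots,k\}$, repetitions being allowed. It is finite precisely when $G$ has no isolated edge and at most one isolated vertex. Requiring instead that each of $1,\ldots,|E(G)|$ be used once gives the antimagic labellings of Hartsfield and Ringel \cite{HR}.

Both problems have local versions, in which only neighbours need different sums, and these are settled. Haslegrave \cite{Has} proved the local antimagic conjecture by analysing a random labelling, and Keusch \cite{Keu} proved the 1-2-3 conjecture. As Haslegrave pointed out, a union bound over pairs of vertices already fails for pairs at distance two, so the global problems need something more.

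In a $\delta$-regular graph every sum lies between $\delta$ and $\delta k$, and so $s(G)\geq(n+\delta-1)/\delta$. Faudree and Lehel \cite{FL} conjectured that this is the truth up to an additive constant. The following stronger statement, in which regularity is dropped, is known as the generalised Faudree--Lehel conjecture; see \cite{PW1} for its history.
\begin{con}\label{conj}
There is a constant $C$ such that every graph with $n$ vertices, minimum degree $\delta\geq1$ and no isolated edge satisfies $s(G)\leq n/\delta+C$.
\end{con}
The case $\delta=1$ follows from the bound $s(G)\leq n-1$, valid for $G\neq K_3$, of Aigner and Triesch \cite{AT} and Nierhoff \cite{Nie}. Faudree and Lehel themselves showed that $s(G)\leq\lceil n/2\rceil+9$ for regular graphs. Frieze, Gould, Karo\'nski and Pfender \cite{FGKP} brought in the probabilistic method, and Kalkowski, Karo\'nski and Pfender \cite{KKP} proved that $s(G)\leq6\lceil n/\delta\rceil$. The strongest results are those of Przyby\l o and Wei \cite{PW1,PW2}. They showed that $s(G)\leq(1+o(1))n/\delta+O(1)$ as $\delta\to\infty$, and that for each $\beta>0.8$ Conjecture~\ref{conj} holds for graphs with $\delta\geq n^\beta$. Their bounds do not give the correct leading term for any fixed $\delta\geq2$. There has also been recent progress on the related conjectures of Alon and Wei \cite{AW} about spanning subgraphs with evenly distributed degrees; see \cite{FLP,MX,MPS,CTW}.

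We prove Conjecture~\ref{conj} in full (Theorem~\ref{main}). The original conjecture is the special case of regular graphs.

A random labelling cannot work unaided, since in the extremal cases all but $O(\delta)$ of the possible sums must occur exactly once. We use one to spread the sums almost evenly, and then correct it exactly. The random model comes from \cite{FGKP}; it was also used in \cite{PW1,PW2}, and Fox, Luo and Pham \cite{FLP} analysed it with a martingale different from ours. Adjusting degree counts by local changes is the method of Ma and Xie \cite{MX}. Our corrections are of three kinds. When $\delta$ is small and many vertices have larger degree, there is enough room to apply a hypergraph matching theorem. When $\delta$ is small and few do, we reduce the problem to edge-colouring a bipartite multigraph. When $\delta$ is large, we push all errors into expanders, where they can be cancelled.

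\section{Random thresholds and rounding}
Until Section~\ref{sec:main}, $G$ has $n$ vertices and minimum degree at least $\delta\geq2$, and $n$ is sufficiently large. We write $d_v$ for the degree of $v$ and set $K:=n/\delta$. A vertex is \emph{tight} if $d_v=\delta$ and \emph{loose} otherwise. Implied constants are absolute, and we omit floors where they play no role.

Besides the inequalities of Chernoff and McDiarmid, we use two concentration results. The \emph{read-$k$ bound} \cite{Fin,GLSS} says that if $Y_1,\ldots,Y_n\in[0,1]$ are functions of independent variables, each of which influences at most $k$ of them, then $\sum Y_j$ differs from its mean by $t$ or more with probability at most $2\exp(-2t^2/kn)$. Freedman's inequality \cite{Fre} implies that a martingale with increments bounded by $M$, and conditional variances summing to at most $V$, changes by $O(\sqrt{\lambda V}+\lambda M)$ with probability at least $1-2e^{-\lambda}$.

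By integrality of flows, real labels on a bipartite graph can be rounded up or down so that each vertex sum is also rounded up or down. We call this \emph{bipartite rounding}. We also need a form of the Beck--Fiala theorem \cite{BF}, and a simple greedy argument.

\begin{lem}\label{round}
Suppose each of finitely many objects has a probability distribution on a finite set of non-negative vectors of $\ell_1$-norm at most $m$. Then we can choose one vector for each object so that their sum differs from the sum of the expectations by at most $2m$ in every coordinate.
\end{lem}
\begin{proof}
Call a vector floating if its probability lies in $(0,1)$, and call a coordinate live if the entries of the floating vectors in it add to more than $2m$. If $f>0$ vectors float, then fewer than $f/2$ coordinates are live and at most $f/2$ objects have floating vectors. So we can vary the floating probabilities, preserving the total for each object and the expectation of each live coordinate, until one vector stops floating. Repeat this. A coordinate changes by at most $2m$ after it ceases to be live.
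\end{proof}

\begin{lem}\label{greedy}
Let $B$ be a set of vertices and $E'$ a set of edges, such that no two vertices of $B$ meet the same subset of $E'$. If each edge of $E'$ has $2|B|+1$ permitted labels, and the other labels are fixed, then the sums on $B$ can be made distinct.
\end{lem}
\begin{proof}
Label $E'$ in order. Each pair in $B$ forbids one label for the last edge meeting exactly one of its members, and each edge is involved in this way with at most $2|B|$ pairs.
\end{proof}

The random model is as follows. Give each vertex $v$ of a graph $F$ an independent \emph{score} $u_v$, uniform on $[0,1]$. Call $v$ \emph{low} if $u_v<\frac12$ and \emph{high} otherwise. An edge is \emph{on} if the scores at its ends add to more than $1$, and the \emph{class} $D_v$ is the number of on edges at $v$. If $v$ has $d$ neighbours $w$, the points $1-u_w$ cut $[0,1]$ into intervals $J_v(0),\ldots,J_v(d)$, and $D_v=i$ exactly when $u_v\in J_v(i)$. By symmetry, $D_v$ is uniform on $\{0,\ldots,d\}$.

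List the vertices as $v_1,v_2,\ldots$ in decreasing order of $|u_v-\frac12|$, and put $\sigma_t=1$ if $v_t$ is low and $\sigma_t=-1$ otherwise. The order is uniformly random, the signs are independent and uniform, and an edge is on exactly when its earlier end is high. The next lemma shows that, for nearly regular graphs, the fluctuations in the class counts come almost entirely from the signs.

\begin{lem}\label{mart}
Let $F$ have $n$ vertices and maximum degree at most $\Lambda\delta$, where $1\leq\Lambda\leq n^{0.001}$, and let $\log^2n\leq\lambda\leq n^{0.001}$. Let $W$ be a set of vertices of degree at least $\delta$, fix integers $(i_w)_{w\in W}$, and put $Z=|\{w\in W:D_w\leq i_w\}|$. The following hold with probability $1-e^{-\Omega(\lambda)}$.
\begin{enumerate}
\item[(a)] $|Z-\EE Z|=O(\Lambda\lambda^2\sqrt{|W|})$.
\item[(b)] Suppose $\delta\geq n^{0.49}$ and $|W|\geq n-n^{0.8}$, and that for some $i$ every $w\in W$ has degree at most $\delta+2\sqrt\delta$ and $|i_w-i|\leq2\sqrt\delta$. Then $|Z-\EE Z|\leq\max_t|\sigma_1+\cdots+\sigma_t|+n^{0.45}$.
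\end{enumerate}
\end{lem}
\begin{proof}
Expose the pairs $(v_t,\sigma_t)$ in turn. At a given time let $U$ be the set of unexposed vertices and $r=\delta|U|/n$. Let $r_w$ be the number of neighbours of $w$ in $U$, and $p_w$ the number of its exposed high neighbours. For $w\in U$, the class $D_w$ is conditionally uniform on $\{p_w,\ldots,p_w+r_w\}$. Call $w\in W\cap U$ \emph{active} if $p_w\leq i_w<p_w+r_w$, and then put $f_w=(i_w-p_w+1)/(r_w+1)$. For all other $w\in W$, the event $D_w\leq i_w$ is already decided.

Let $v$ be the next vertex, with sign $\sigma$, and let $\alpha_v$ indicate that it is active. The conditional expectation of $Z$ changes by
\[\Delta=\begin{cases}\alpha_v(1-f_v)+\sum_wf_w/r_w&\text{if }\sigma=1\,;\\
-\alpha_vf_v-\sum_w(1-f_w)/r_w&\text{if }\sigma=-1\,,\end{cases}\]
where the sums are over the active neighbours of $v$. Averaging over $v$ and $\sigma$ gives $\EE|\Delta|\leq\min\{1,|W|/|U|\}$.

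With probability $1-e^{-\Omega(\lambda)}$, at all times every vertex has $r_v\leq2\Lambda r+\lambda$, and every $w\in W$ has $r_w\geq r/2$ provided $r\geq\lambda$. We stop the process if this fails. Then $|\Delta|=O(\Lambda\lambda)$, so the conditional variances sum to $O(\Lambda\lambda|W|\log n)$, and Freedman's inequality gives (a).

For (b), put $\omega=\lambda\sqrt\delta$ and $r_0=|\delta-2i|$. We may also stop unless every $w\in W$ has $|r_w-r|\leq\omega$ and $|p_w-(\delta-r)/2|\leq\omega$. While $r\geq r_0+10\omega$, all of $W\cap U$ is active and the numbers $f_w$ agree to within $O(\omega/r)$. So if $v\in W$ has $e_v$ neighbours in $U\setminus W$, then $\Delta=\sigma+O((\omega+e_v)/r)$; and if $v\notin W$, then $\Delta=O(\Lambda)$. Since $\sum_{v\in U}e_v=O(\Lambda r|U\setminus W|)$, in this period
\[\EE|\Delta-\sigma|=O\bigl(\omega/r+\Lambda\min\{1,n^{0.8}/|U|\}\bigr)\,.\]
The next $20\omega n/\delta$ steps have $\EE|\Delta|\leq1$, and after that no vertex is active. Consider the martingale with increments $\Delta-\sigma$ in the first period and $\Delta$ afterwards. Its conditional absolute increments sum to at most $n^{0.81}$, and (b) follows from Freedman's inequality.
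\end{proof}

\section{Bounds for separate ranges of degree}
We treat three ranges, each by a different method. The boundaries between them are determined by the following theorem of Delcourt and Postle \cite{DP}, stated in the special case that we need.

\begin{thm}\label{dp}
There is $\alpha>0$ such that the following holds for all large $N$. Let a hypergraph, with repeated edges allowed, have vertex set $\mathcal A\cup\mathcal B$, and let each edge consist of one vertex of $\mathcal A$ and at most four of $\mathcal B$. Suppose that vertices of $\mathcal A$ have degree at least $(1+N^{-\alpha})N$, vertices of $\mathcal B$ have degree at most $N$, and any two vertices lie in at most $N^{3/4}$ common edges. Then some matching covers $\mathcal A$.
\end{thm}
Set $c=\min\{\alpha/10,10^{-3}\}$ and $c_0=c/20$.

\subsection{Small minimum degree and many loose vertices}
\begin{thm}\label{many}
Suppose $\delta\leq n^{c_0}$ and at least $n^{1-c}$ vertices are loose. Then for each integer $b\geq1$ there is an irregular labelling with labels in $[b,b+K]$.
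\end{thm}
\begin{proof}
Put $k=\lfloor K(1-n^{-2c}/2)\rfloor$, and let $\delta_v$ be $\delta$ for tight $v$ and $\delta+1$ for loose $v$. Then
\begin{equation}\label{room}\sum_v1/\delta_v\leq K(1-n^{-2c})\leq k(1-n^{-2c}/3)\,.\end{equation}

By Hall's theorem, every vertex can choose a neighbour so that each $v$ is chosen at most $\lceil d_v/\delta\rceil$ times. A minimal set of these edges covering all vertices is a star forest $T$, in which a centre $v$ has at most $\lceil d_v/\delta\rceil+1$ leaves. From each star with more than three leaves, remove leaves in pairs until two or three remain. The removed pairs and the remaining stars are the \emph{gadgets}.

Let $m_v$ be the number of remaining leaves if $v$ is a centre, and $1$ otherwise. Then $m_v\leq\delta_v$, and $v$ has at least $\delta_v-m_v$ edges outside $T$. This is clear unless $v$ was the centre of $j\geq4$ leaves, and then $d_v-j\geq(j-2)(\delta-1)-1\geq\delta-1$. Designate $\delta_v-m_v$ of these edges as \emph{main} at $v$.

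Give each end $v$ of each edge outside $T$ a score, namely $u_v$ if the edge is main at $v$ and a fresh score otherwise. Each edge $e$ will have a fixed integer offset $y_e\in[0,\sqrt n)$, chosen below, and label $b+y_e+x_e$. For $e\notin T$ let $x_e$ be $k$ if $e$ is on and $0$ if not. Each gadget has a parameter $t\in\{0,\ldots,k-1\}$. For a removed pair, its two edges of $T$ have $x_e=t$ and $x_e=k-1-t$, so they add a constant to the centre. For a star with centre $v$ and $m$ leaves, draw $m-1$ fresh scores, let $\xi$ count those exceeding $1-u_v$, and give its edges the values
\[\lfloor(k\xi+t+j)/m\rfloor\,,\qquad 0\leq j<m\,,\]
which add to $k\xi+t$. All labels lie in $[b,b+K]$, and the sums in a gadget depend on no other gadget's parameter.

Suppose $t$ is uniform. For a leaf $v$, the value $x_e$ on its edge of $T$ is uniform modulo $k$, and the number of its main edges which are on is uniform on $\delta_v$ values. For a centre, that number plus $\xi$ is uniform on $\delta_v$ values. In each case this count is independent of the other contributions to $S_v$, since $G$ is simple. Hence $\PP(S_v=x)\leq1/(k\delta_v)$ for every $x$.

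We now choose the offsets. Modulo $k$, each $S_v$ is a constant $o_v$ plus the values $x_e$ that $v$ receives from its own gadget. For two vertices $v,w$ of a gadget, let $\varphi_{vw}$ be $o_v+o_w$ for a removed pair, $o_v-o_w$ for two leaves of a star, and $o_v-mo_w$ if $v$ is a centre with $m$ leaves. The same combination of $S_v$ and $S_w$ is congruent to $\varphi_{vw}+O(1)$. The error is at most $1$ for two leaves, and is $0$ when $m=1$.

Each $\varphi_{vw}$ depends on some offset, since $w$ has an edge missing $v$, and all coefficients have modulus at most $3$. Each offset appears in at most six of these forms. Choose the offsets in turn, so that a form whose last offset is being chosen avoids the residues $0,\pm1$ and any residue already taken by $n^{0.6}$ forms. Only $O(n^{0.4})$ choices are forbidden, so this is possible.

Form a hypergraph with an edge for each gadget and each $t$ making the sums in that gadget distinct; the edge consists of the gadget and these sums. By the choice of offsets, each gadget has degree $k-O(1)$ and all codegrees are $O(n^{0.6})$. By \eqref{room}, each integer has expected degree at most $k(1-n^{-2c}/3)$. Each score influences at most $\delta+2$ gadgets, so by the read-$k$ bound we may assume that every integer has degree at most $N=k(1-n^{-2c}/4)$. Theorem~\ref{dp} now chooses the parameters so that all sums are distinct.
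\end{proof}

\subsection{Small minimum degree and few loose vertices}
Let $A$ be the set of tight vertices and $B$ the set of loose ones. In this section $\delta\leq n^{c_0}$, $|B|<n^{1-c}$, and no component of $G$ is a cycle. We shall give the tight vertices distinct sums, and make the sums at the loose vertices larger than all of these.

Call an edge between $A$ and $B$ a \emph{half-edge}. A \emph{cover} is a partition of $A$ into edges (\emph{dominoes}), odd cycles and \emph{single vertices}. Each single vertex has a chosen half-edge, and no loose vertex of degree less than $2\delta$ may meet more than two chosen half-edges.

Covers exist. Split each loose $v$ into $\lceil d_v/\delta\rceil$ vertices of degree at most $\delta$. By K\"onig's edge-colouring theorem, the bipartite double cover has a matching containing both copies of each tight vertex. On $A$ this gives directed cycles, and directed paths whose last vertex has an arc to $B$. Break the even cycles and the paths into dominoes, leaving the last vertex of a path single if necessary.

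Fix a cover with as few vertices on cycles as possible. Then no cycle has a chord, an edge to another cycle, or an edge to a loose vertex of degree at least $2\delta$. If $n_1$ tight vertices lie on cycles and $n_2$ do not, then $(\delta-2)n_1\leq\delta n_2+2\delta|B|$, and $n_1=0$ if $\delta=2$. So $n_2\geq n/5$. Write each cycle as $zc_1\cdots c_{2m}$, and regard $c_1c_2,c_3c_4,\ldots$ as dominoes too. The dominoes, the chosen half-edges and the edges $zc_1$ are \emph{flexible}.

Let $B_1$ be the set of loose vertices with at most one loose neighbour. By Hall's theorem they have distinct tight neighbours; call these neighbours, and the corresponding half-edges, \emph{private}. At each loose $v$ choose some \emph{heavy} edges, including its private one if any: $2\delta$ of them if $d_v\geq2\delta$, and $\delta+1$ otherwise.

We first solve the problem at a coarse scale. Put $q=10^{10}$.

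\begin{lem}\label{coarse}
The edges meeting $A$ can be given \emph{levels} $x_e\in\{0,\ldots,q\}$ with the following properties, where the \emph{cell} of $v\in A$ is $\sum_{e\ni v}x_e$.
\begin{enumerate}
\item[(i)] Flexible edges have $x_e\leq q-1$. Edges of cycles have $1\leq x_e\leq q-1$, and dominoes on cycles have $x_e\leq q-2$.
\item[(ii)] Private vertices have cell $q\delta-6$, and private half-edges have level in $[q-6,q-2]$. Other heavy half-edges have level $q-2$ if flexible and $q$ if not.
\item[(iii)] Each cell has at most $K/q+O(1)$ vertices, even after adding $|B|$ dummy vertices to the cell $q\delta-6$.
\end{enumerate}
\end{lem}
\begin{proof}
Pair up all but at most $\delta+1$ single vertices so that paired vertices are non-adjacent, and give the chosen half-edges of the others level $0$. These pairs and the dominoes not on cycles are the \emph{clean pairs}; there are at least $n/11$ of them. The flexible edges of a clean pair will have a common level in $\{0,\ldots,q-1\}$, which we choose last.

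Give a score to each tight vertex and to the loose end of each half-edge. An edge which is not flexible gets level $q$ if it is on and $0$ if not, except that on a cycle we use $q-1$ and $1$. On each cycle, every domino except $c_1c_2$ gets a uniform level $t\in\{5,\ldots,q-6\}$. For $zc_1$ and $c_1c_2$, choose $t$ in the same way, let $\xi$ indicate that a fresh score exceeds $1-u_{c_1}$, and use the levels $\lfloor(q\xi+t)/2\rfloor$ and $\lceil(q\xi+t)/2\rceil$.

Write a cell as $qi+\tau$ with $0\leq\tau<q$, and call $i$ its class and $\tau$ its \emph{row}. As in Theorem~\ref{many}, the class of each tight vertex is uniform on $\{0,\ldots,\delta-1\}$. A vertex on a cycle has row in $[1,q-2]$, and lies in any given cell with probability at most $1/(\delta(q-10))$. For a clean pair $(v,w)$, each of $J_v(i)$ and $J_w(j)$ is shorter than $1/(4\delta)$ with probability at most $\frac14$, and neither depends on $u_v$ or $u_w$. So the pair has classes $(i,j)$ with probability at least $1/(32\delta^2)$. Each random variable influences $O(\delta)$ vertices, so we may fix an outcome in which all the corresponding counts are within $n^{0.6}$ of their means.

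Next consider the tight ends of heavy half-edges. Reset each edge at these vertices to level $q-2$ if it is flexible or on a cycle, and to $q$ otherwise. Then adjust the private half-edges to obtain (ii), and add the dummy vertices. Whenever we alter an edge we \emph{freeze} its tight ends. If a clean pair contains a frozen vertex, we fix its level, arbitrarily unless specified, and freeze both its vertices. So far $O(\delta^2|B|)$ vertices are frozen.

The number of vertices in classes $0,\ldots,i$ is now $(i+1)K+O(\delta^2n^{1-c})$. We make it exactly $\lfloor(i+1)K\rfloor$, for each $i$. To move a vertex from class $i$ to $i+1$, take an unfrozen vertex $v$ of class $i$ in a clean pair, having no frozen neighbour. It has an inflexible edge $vw$ of level $0$. Raise this to $1$, and give the pair containing $v$ level $q-1$. If $w$ lies in a clean pair, give that pair level $1$. No vertex except $v$ changes class. Downward moves are similar, lowering a level from $q$ to $q-1$ and giving the pair containing $v$ level $0$. In all only $O(\delta^4n^{1-c})=o(K/\delta)$ vertices are frozen or adjacent to frozen vertices, so a suitable $v$ always exists. At the end there are $N_{ij}\geq K/(400\delta)$ unfrozen clean pairs with classes $(i,j)$.

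It remains to choose rows for these pairs. Let $f(i,\tau)$ count the other vertices, including dummies, in cell $qi+\tau$, and put
\[\varepsilon(i,\tau)=\frac1q\sum_{\tau'}f(i,\tau')-f(i,\tau)\,,\qquad g(i,\tau)=\varepsilon(i,\tau)+Kq^{-3/2}\,.\]
Our estimates for cycles give $-20K/q^2\leq\varepsilon(i,\tau)\leq2K/q$, and $\sum_\tau\varepsilon(i,\tau)=0$. Hence $g(i,\tau)\geq\frac12Kq^{-3/2}$ and $\sum_\tau g(i,\tau)^2\leq81K^2/q^2$. Assign, fractionally,
\[\frac{g(i,\tau)\,g(j,\tau)}{2\sum_lg(l,\tau)}\]
pairs with classes $(i,j)$ to row $\tau$. This puts $g(i,\tau)$ vertices into cell $qi+\tau$. It uses at most $81K/(\delta\sqrt q)\leq N_{ij}$ pairs with classes $(i,j)$, and we spread the remaining pairs evenly over the rows. All cells of a class now have the same fractional size, which is at most $(K+1)/q$. Lemma~\ref{round} gives (iii).
\end{proof}

We next separate the vertices within each cell. Let $H$ be a multiple of $4$ exceeding $K/q$ by a sufficiently large constant.

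\begin{lem}\label{fine}
The edges meeting $A$ have integer labels in $[-O(1),qH+O(1)]$ such that the tight vertices have distinct sums, and those in cell $j$ have sums in $[jH,(j+1)H)$. Each half-edge has label in $[Hx_e-O(1),H(x_e+1)+O(1)]$.
\end{lem}
\begin{proof}
Start with the labels $Hx_e$. We first make bounded changes, which add $r_v\in\{0,1,2,3\}$ to the sum at each tight $v$. Each domino will have one end with $r_v\in\{0,1\}$ and the other with $r_v\in\{2,3\}$.

Regard the paths $zc_1c_2$, the other dominoes and the single vertices as \emph{units}. A domino unit meeting no half-edge has $2\delta-2$ edges to other units, and every unit has at most $3\delta$. So each such domino can choose an adjacent unit, with no unit chosen more than three times. A minimal set of these adjacencies covering all such dominoes splits the units into connected groups of at most five. Each group meets a half-edge, contains a path $zc_1c_2$, or consists of between two and five dominoes.

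In the first case, a spanning tree and a half-edge let us add any vector $(r_v)$ to the sums in the group. In the second, a spanning tree and the odd cycle let us add any vector with even total. In both cases choose $(r_v)$ randomly as follows. A domino unit gets $\{0,2\}$ or $\{1,3\}$ in random order, and a single vertex gets a uniform value. In a path, $c_1$ and $c_2$ get uniform elements of $\{0,1\}$ and $\{2,3\}$ in random order, and $r_z$ is uniform subject to the total being even.

In the third case, take a spanning tree containing the dominoes, and 2-colour it. We can add any vector for which the differences across the dominoes, taken from the first colour to the second, add to zero. For these differences take a random permutation of
\[(2,-2),\quad(1,2,-3),\quad(2,-2,2,-2)\quad\text{or}\quad(1,2,-3,2,-2),\]
multiplied by a random sign. Realise a difference $\pm1$ by $\{1,2\}$, a difference $\pm3$ by $\{0,3\}$, and a difference $\pm2$ by $\{0,2\}$ or $\{1,3\}$ at random.

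In every case each $r_v$ is uniform, and each edge changes by $O(1)$. By Lemma~\ref{round} we can make the choices so that, for all $j$ and $r$, at most $H/4$ vertices in cell $j$ have $r_v=r$.

Form a multigraph on the pairs $(j,r)$. Each domino gives an edge, and each single vertex and each vertex $z$ gives a pendant edge. This multigraph is bipartite with maximum degree at most $H/4$, so it has a proper edge-colouring with colours $0,\ldots,H/4-1$. For a domino or single vertex of colour $\gamma$, add $4\gamma$ to its flexible edge. For a vertex $z$ of colour $\gamma$, add $2\gamma$ and $-2\gamma$ alternately round its cycle, starting at $z$. A vertex in cell $j$ now has sum $jH+4\gamma+r_v$, so the sums are distinct. The bounds on the labels follow from Lemma~\ref{coarse}(i).
\end{proof}

\begin{thm}\label{few}
Suppose $\delta\leq n^{c_0}$, fewer than $n^{1-c}$ vertices are loose, and no component is a cycle. Then for each integer $b\geq1$ there is an irregular labelling with labels in $[b,b+K+O(1)]$.
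\end{thm}
\begin{proof}
Use Lemma~\ref{fine}, and give edges within $B$ the label $qH$. Add the same number $b+O(1)$ to all labels so that they are at least $b$. The tight sums remain distinct.

By Lemma~\ref{greedy}, we can lower edges within $B$ by at most $2|B|$ each so that the sums on $B\setminus B_1$ become distinct. The private vertices all lie in one cell, whose interval of sums has at least $|B|$ unused values. Release their sums, and consider the vertices $v\in B_1$ in turn. By changing the private half-edge by less than $H$, we can give the private neighbour of $v$ any of more than $|B|$ available values in this interval. One of these makes $S_v$ different from the sums of all loose vertices already treated.

Finally, disregard the common addition. Tight sums are less than $\delta qH$. At a loose vertex, the heavy edges alone total at least $(\delta+1)qH-11H-o(K)$ if there are $\delta+1$ of them, and at least $2\delta(q-8)H$ otherwise. There are more than $\delta$ heavy edges, so restoring the common addition leaves every loose sum above every tight sum. Since $qH=K+O(1)$, the labels are as required.
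\end{proof}

\subsection{Large minimum degree}
In this section $n^{c_0}\leq\delta\leq n^{0.81}$, and we use labels in $[1,M]$, where $M=\lceil K\rceil+10$. We find a random labelling in which no interval contains too many sums, choose distinct targets close to these sums, and push the errors into bipartite expanders. Each expander imposes one linear equation on its targets, which we satisfy by altering them slightly.

\paragraph{The initial labelling.}
While some edge joins two vertices of degree greater than $4\delta$, give it label $1$ and delete it. From now on $G$ and $d_v$ refer to what remains. The deleted edges add fixed amounts to some sums, at vertices with $d_v\geq4\delta$. Put $\ell=\log n$ and
\[\eta=\frac1n\sum_v\frac{d_v-\delta}{d_v+1}\,,\quad a=\Bigl\lceil\frac{(1-\eta/2)n}{\delta+1}\Bigr\rceil\,,\quad h=\frac a{\delta+1}\,,\quad\rho=1+\Bigl\lfloor\frac{\eta K}{10}\Bigr\rfloor\,.\]
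Then $a\geq K/3$ and $a+h+2\rho+2\leq M$. There are two cases.
\begin{itemize}
\item In the \emph{roomy} case $\rho\geq h/\ell^{1000}$. Set $\kappa=\rho$, $\mu=\ell^{1000}$ and $\lambda=n^{c_0/10}$.
\item Otherwise we are in the \emph{rigid} case. Set $\kappa=\lfloor h\rfloor$, $\mu=\ell$ and $\lambda=\ell^2$. Here
\begin{equation}\label{rigid}\rho\delta+\eta n=O(a\ell^{-1000})\quad\text{and}\quad\sqrt n=O(a\ell^{-500})\,.\end{equation}
\end{itemize}
In both cases $\kappa\delta=\Omega(\delta+\eta n+a/\mu)$. Choose $L=\Theta(\kappa\delta/\mu^3)$ so that either $L\leq a/10$ or $L$ is a multiple of $a$, and put
\[L_1=L/\mu^{21}\,,\qquad L_0=L/\mu^{22}\,,\qquad\Lambda=\mu^{25}\,,\qquad\phi=\mu^{-2}\,.\]
We say that an event holds \emph{very probably} if it fails with probability $e^{-\Omega(\lambda)}$.

A vertex is \emph{narrow} if $d_v\leq(1+\mu^{-5})\delta$ and \emph{wide} otherwise. It is \emph{huge} if $d_v>\Lambda\delta$ and \emph{ordinary} otherwise. There are $n'=O(\mu^5\eta n)$ wide vertices, of which at most $2\eta n$ are huge.

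Form a graph $F$ from $G$ as follows. For each huge $v$ in turn, while $v$ has two non-adjacent neighbours $w,w'$, replace $vw$ and $vw'$ by $ww'$. The neighbours of $v$ have degree at most $4\delta$, so at most $4\delta+1$ edges remain at $v$. Ordinary vertices keep their degrees, and each edge of $G$ corresponds to an edge of $F$.

Take two independent systems of scores $u_v,u'_v$ on $F$, with classes $D_v,D'_v$. The words low and high refer to $u_v$. For an edge $e$ of $G$, let $\xi_e,\xi'_e$ indicate whether the corresponding edge of $F$ is on in the two systems. Give $e$ the label
\[1+\rho+a\xi_e+h\xi'_e\,,\]
rounded up or down by Lemma~\ref{round}. For ordinary $v$ we then have
\begin{equation}\label{sum}S_v=o_v+aD_v+hD'_v+O(1)\,,\end{equation}
where $o_v$ is a constant, equal to $(1+\rho)d_v$ if $d_v<4\delta$. Very probably $hD'_v=hd_vu'_v+o(L_0)$ for all ordinary $v$. The pairs replaced at a huge vertex are disjoint, so very probably $S_v\geq ad_v/4$ for all huge $v$.

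In the roomy case any label may be changed by $\kappa$ in either direction. In the rigid case it may be decreased by $\kappa$ if $\xi'_e=1$ and by $a$ if $\xi_e=1$, and it may be increased by these amounts if the respective indicator is $0$.

Independently \emph{mark} each wide vertex with probability $\mu^{-6}$. Very probably the number $m$ of marked vertices is at most $2\mu^{-6}n'+\lambda=O(\eta n/\mu)+\lambda$. The \emph{position} of a vertex is $S_v$. A marked vertex also has two \emph{phantoms}, with positions $S_v\pm Ld_v/\delta$; these will provide alternative targets for it.

\begin{lem}\label{disc}
With probability at least $\exp(-O(\lambda^{2/3}))$, every interval $I$ of integers contains the positions of at most $|I|+L_0$ ordinary vertices and their phantoms, and at most $0.6|I|+L_0$ if $I$ lies above $10n$.
\end{lem}
\begin{proof}
We may assume $|I|\leq3n$, and only polynomially many intervals matter. Fix the marks, and let $\theta$ be the sum of $1/(d_v+1)$ over ordinary vertices and their phantoms. Since $\sum_v1/(d_v+1)=(1-\eta)n/(\delta+1)$, we have $\theta\leq a+2\lambda/\delta$. Only vertices with $d_v\geq4\delta$ reach $10n$, and they and their phantoms contribute at most $0.6a$ to $\theta$.

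Given $D'_v$, the probability that a position lies in $I$ is at most $1/(d_v+1)$ times the number of integers $i$ for which taking $D_v=i$ in \eqref{sum} puts it there. We ignore the $O(1)$ term by enlarging $I$ slightly. This number is $\lfloor|I|/a\rfloor$ or $\lceil|I|/a\rceil$. As $a=(\delta+1)h$, its mean over $D'_v$ is at most
\[\frac{|I|}a+\frac1{\delta+1}+\frac{d_v-\delta}{d_v+1}\,.\]
By the read-$k$ bound with $k=\Lambda\delta+1$, the expected count given the scores $u'$ is very probably at most
\[\theta|I|/a+O\bigl(K/\delta+\eta K+\sqrt{K\Lambda\lambda}\bigr)\leq|I|+o(L_0)\,.\]
Above $10n$ we get $0.6|I|+o(L_0)$ in the same way.

Now fix the scores $u'$. By Lemma~\ref{mart}(a), applied to the vertices and to each kind of phantom at both ends of $I$, the count is very probably within $O(\Lambda\lambda^2\sqrt n)$ of its mean. This is $o(L_0)$ in the rigid case, by \eqref{rigid}, and also if $\kappa\delta\geq n^{0.505}$.

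In the remaining case $n^{0.49}\leq\delta\leq n^{0.505}$ and $\eta n=O(n^{0.505})$. So fewer than $n^{0.8}$ vertices have $d_v>\delta+\sqrt\delta$, and these include all marked vertices. Apply Lemma~\ref{mart}(a) to the ordinary ones among them, and Lemma~\ref{mart}(b) to all the vertices of smaller degree. A simple random walk stays within $\sqrt n\lambda^{-1/3}$ of the origin for $n$ steps with probability at least $\exp(-O(\lambda^{2/3}))$. When it does, the total error is $O(\sqrt n\lambda^{-1/3})$. This is $o(L_0)$, since $\kappa\delta=\Omega(\sqrt{n/\mu})$.
\end{proof}

Every other property that we require of the scores and marks holds very probably, so we may assume that all of them hold together with Lemma~\ref{disc}.

\paragraph{Pieces.}
Let $X=\{v:u_v<\frac12<u'_v\}$ and $Y=\{v:u'_v<\frac12<u_v\}$. The \emph{core} consists of $X$, $Y$ and the huge vertices. A \emph{core edge} is an edge of $G$ whose corresponding edge of $F$ lies within $X$ or within $Y$. It has $\xi_e\neq\xi'_e$, so its label may be changed by $\kappa$ in either direction.

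Very probably each core vertex meets at least $d_v/10$ core edges. A maximum cut then gives a bipartite graph $G^*$ of core edges in which each core vertex has degree at least $d_v/20$. Write $\vol(Q)=\sum_{v\in Q}d_v$, and let $e(\cdot)$ count edges of $G^*$. We extract expanders by a standard extremal argument, in the manner of Koml\'os and Szemer\'edi \cite{KS}.

\begin{lem}\label{pieces}
The core can be partitioned into \emph{pieces} and a \emph{remainder}, depending only on which scores are below $\frac12$, with the following properties.
\begin{enumerate}
\item[(i)] A piece $P$ of volume $V$ has $e(P)\geq\phi V$, and $e(Q,P\setminus Q)\geq\phi\vol(Q)$ whenever $Q\subseteq P$ and $\vol(Q)\leq V/2$. Also $|P|\geq\phi\delta$, and $d_v\leq V/(\phi\delta)$ for each $v\in P$.
\item[(ii)] The remainder can be ordered so that each of its vertices has at most $d_v/200$ earlier neighbours in $G^*$.
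\end{enumerate}
\end{lem}
\begin{proof}
Repeatedly remove a minimal non-empty set $P$ with $e(P)\geq\phi\vol(P)\log_2\vol(P)$. Minimality gives $e(Q,P\setminus Q)\geq\phi\vol(Q)\log_2(V/\vol(Q))$ for proper subsets $Q$. In particular each $v\in P$ has at least $\phi\min\{d_v,V-d_v\}$ neighbours in $P$, each of degree at least $\delta$. Since $\phi\delta>1$, this minimum is $d_v$, and (i) follows. Every non-empty subset of the remainder contains a vertex with at most $4\phi d_v\log_2n\leq d_v/200$ neighbours in that subset, which gives (ii).
\end{proof}

Write $P^+$ and $P^-$ for the two sides of a piece in $G^*$. Call $P$ \emph{wide} if its wide vertices have volume at least $\phi V/2$, and \emph{narrow} otherwise. By Lemma~\ref{pieces}(i), a wide piece has $\Omega(\mu^{-4}\delta)$ wide vertices, and very probably its marked vertices have volume $\Omega(\mu^{-8}V)$. In a narrow piece we shall instead exchange targets between the two sides. Put $z_i=(1+\rho)\delta+a(i+0.7)$ for $i<\delta/2$, and $z_i=(1+\rho)\delta+a(i+0.2)$ otherwise.

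\begin{lem}\label{pairs}
Very probably the following holds for every narrow piece. For each $\tau\in\{-L,0,L\}$ there are $\Omega(\mu^{-15}V/\delta)$ pairs of narrow vertices $v\in P^+$, $w\in P^-$ with $|S_v-S_w-\tau|\leq L/5$, and all these pairs are disjoint. For $\Omega(\mu^{-18}\delta)$ different classes $i\leq\delta$, one of the pairs with $\tau=0$ has both positions within $L/5$ of $z_i$.
\end{lem}
\begin{proof}
At least $\phi V/2$ edges of the piece join narrow vertices. Suppose that half of them lie within $X$. (The case of $Y$ is symmetric, with $0.2$ in place of $0.7$ and classes near $[0.6\delta,0.9\delta]$.) Then each side has $\Omega(\phi V/\delta)$ narrow vertices in $X$, and we allocate a third of them to each $\tau$. By \eqref{sum}, a narrow vertex has
\[S_v=(1+\rho)\delta+aD_v+au'_v+o(L)\,.\]
Write $\tau=sa+r$, with $s$ an integer and $|r|\leq a/10$, and put $\beta=\min\{L/(10a),1/10\}=\Omega(\mu^{-4})$. Keep the vertices of $P^+$ with $u'_v-r/a\in[0.7,0.7+\beta]$, and those of $P^-$ with $u'_w\in[0.7,0.7+\beta]$. Very probably $\Omega(\mu^{-6}V/\delta)$ vertices remain on each side. Split these into groups of size $g=\delta/\mu^9$, and match groups on opposite sides. It suffices to show that, for two matched groups, there are $\Omega(g^2/\delta)$ classes $i\in[0.1\delta,0.4\delta]$ such that $i+s$ occurs in the first group and $i$ in the second.

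The lengths of the intervals $J_v(i)$ are normalised independent exponential variables. So very probably each narrow $v$ has at most $0.02\delta$ intervals shorter than $0.01/\delta$, and $J_v(i)\subseteq[0,\frac12]$ for all $i\leq0.41\delta$. Condition on the set of low vertices, the scores of the high vertices, and all the scores $u'$. This determines the intervals contained in $[0,\frac12]$, and the classes of the low vertices are now independent.

Note that $|s|=o(\delta)$. For at least $0.2\delta$ values of $i$, the relevant interval has length at least $0.01/\delta$ for at least half of each group. Each such $i$ succeeds with probability $\Omega(g^2/\delta^2)$. The number of successes is a function of $2g$ independent classes, and changing one of them alters it by at most $1$. McDiarmid's inequality completes the proof.
\end{proof}

\paragraph{Reserved values.}
To obtain exact control of each piece, we \emph{plant} a few of its vertices, reserving values for them in advance.

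For a wide piece, let $d^*$ be the least degree among its $\lceil3\log_2n\rceil$ marked vertices of largest degree, and choose $J$ with $4Ld^*/\delta\leq2^J<8Ld^*/\delta$. Plant $J$ of these vertices. For $0\leq j<J$, the $j$th one will have two reserved values $y,y+2^j$, with $y$ within $L$ of its position. In total this reserves $O(\ell\mu^4n'/\delta)=o(L_0)$ values.

For a narrow piece, choose $J$ with $4L\leq2^J<8L$. Select each class $i\leq\delta$ independently with probability $\mu^{-30}$, once for all pieces. In each narrow piece, plant $J+1$ of the pairs from the last sentence of Lemma~\ref{pairs}, chosen at random among those in selected classes. There are at most $K/\phi$ pieces. So by Chernoff's inequality we can arrange that $O(\mu^{-30}\delta)=o(L_0)$ classes are selected, and that each is used by at most $\mu^{53}(1+K/\delta)$ planted pairs. Consequently each interval of length $O(L)$ contains the positions of only $o(L_0)$ planted vertices.

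The last planted pair of a narrow piece is its \emph{parity pair}. If class $i$ is used by $m_i>0$ parity pairs, reserve a block of $2m_i+1$ consecutive integers starting at $z_i$. These blocks are disjoint, since $m_i=o(a)$. For $0\leq j<J$, the $j$th of the other pairs will have two reserved values $y,y+2^j$, with $y$ within $L$ of $z_i$.

The values $y$ can now be chosen greedily so that all reserved values are distinct. An interval of length $O(L)$ contains $o(L_0)$ reserved values. In any interval, the number of reserved values exceeds the number of planted narrow vertices by at most $o(L_0)$.

\paragraph{Targets.}
The \emph{items} are the unplanted vertices, together with the phantoms of unplanted marked vertices in pieces. We give each item a \emph{range}, which is an interval containing its position. For core vertices and their phantoms it extends $L_1$ in both directions, or $\Lambda L_1$ if the vertex is huge. For a vertex outside the core, it extends $L_1$ in each direction in which the vertex \emph{can move}, as we now define.

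In the roomy case every vertex outside the core can move both ways. It uses the edges whose corresponding edges of $F$ lead to $X$; very probably there are at least $\delta/5$ of these.

In the rigid case, a vertex $v$ outside the core can move down in either of two situations.
\begin{itemize}
\item $u'_v\geq0.1$. It uses the edges whose corresponding edges of $F$ lead to vertices $w\in X$ with $u'_w>0.9$. These have $\xi'_e=1$, and very probably there are at least $\delta/25$ of them.
\item $u'_v<0.1$, so that $v$ is low; $D_v\geq1$; and $w(v)\in Y$, where $w(v)$ is the neighbour in $F$ with least score above $1-u_v$. It uses the single edge corresponding to $vw(v)$, which has $\xi_e=1$.
\end{itemize}
Moving up is defined in the same way, with every score $x$ replaced by $1-x$. Each vertex can move in at least one direction, and all the edges used lead to the core.

We need three further facts in the rigid case. First, very probably all intervals $J_v(i)$ for ordinary $v$ have length at most $\ell^2/\delta$. Call an edge $vw$ of $F$ \emph{close} if $|u_v+u_w-1|\leq\ell^2/\delta$; the edges $vw(v)$ are close. Very probably each vertex $v$ meets at most $\ell^3\Lambda$ close edges in $F$, and at most $\ell^3d_v/\delta$ edges of $G$ corresponding to close edges. Also it has at most $\ell^3d_v/\delta$ neighbours in $G$ with score within $\ell^2/\delta$ of $0$ or $1$.

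Secondly, almost all vertices are tight, by \eqref{rigid}. So by Lemma~\ref{mart}(a), very probably at least $K/12$ tight vertices have $D_v=0$ and $u'_v\in[0.3,0.4]$, and at least $K/12$ have $D_v=\delta$ and $u'_v\in[0.6,0.7]$. These lie outside the core. By the first fact we can choose sets $Z^-$ and $Z^+$ of $\lceil5L_0\rceil$ vertices of these two kinds, with no edges between them. Relabel all edges at $Z^-$ with $1$, and all edges at $Z^+$ with $M$. Each label changes by at most $2h$, so each other sum changes by at most $2h\ell^3d_v/\delta$, which is $o(L_0)$ for ordinary $v$. Positions now refer to the new labelling. The vertices of $Z^-$ are at $\delta$ and can only move up, and those of $Z^+$ are at $\delta M$ and can only move down.

Thirdly, for every interval $I$ lying above $a/4$,
\begin{equation}\label{stuck}\text{at most $|I|/2+O(L_0)$ items in $I$ cannot move down.}\end{equation}
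Indeed, wide vertices and phantoms number $o(L_0)$ by \eqref{rigid}, and a narrow vertex with $D_v=0$ and $u'_v<0.1$ lies below $a/4$. Fix the scores $u$, and consider the low narrow vertices with $D_v\geq1$. Up to an error $o(L_0)$, the position of such a vertex is determined by $u'_v$, while the event $w(v)\in Y$ is determined by $u'_{w(v)}$ and has probability $\frac12$. Apply the read-$k$ bound with $k=\ell^3\Lambda+1$. Very probably, in every interval, the numbers of these approximate positions with $w(v)\in Y$ and with $w(v)\notin Y$ differ by $o(L_0)$. With Lemma~\ref{disc} this gives \eqref{stuck}. In the same way, the corresponding statement for moving up holds for intervals below $\delta M-a/4$.

\begin{lem}\label{targets}
The items can be given distinct unreserved \emph{targets} within their ranges.
\end{lem}
\begin{proof}
For an interval $I$, let $N(I)$ be the number of ranges contained in $I$ plus the number of reserved values in $I$. By Hall's theorem it suffices to show that $N(I)\leq|I|$ whenever $I$ contains a range. There are at most $n+2m+\delta$ items and reserved values altogether, so we may assume $|I|<4n$.

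If $I$ contains the range of a huge vertex or of its phantom, then $I$ lies above $10n$ and $|I|\geq\Lambda L_1=\Omega(\mu\eta n)$. Hence $N(I)\leq0.6|I|+6\eta n+O(L_0)\leq|I|$. So we may ignore huge vertices and their phantoms. By Lemma~\ref{disc} and the choice of reserved values,
\begin{equation}\label{count}\text{each interval $I'$ contains at most $|I'|+4L_0$ positions of items and reserved values,}\end{equation}
provided that $Z^-$ and $Z^+$ are counted at their old positions.

In the roomy case, apply \eqref{count} to $I$ with $L_1$ values removed from each end. This gives $N(I)\leq|I|-2L_1+O(L_0)\leq|I|$.

In the rigid case we have $|I|\geq L_1$. If $I$ lies above $a/4$, apply \eqref{stuck} to its first $L_1/2$ values and \eqref{count} to the rest, obtaining $N(I)\leq|I|-L_1/4+O(L_0)\leq|I|$. The same works if $I$ lies below $\delta M-a/4$. Otherwise $I$ contains the old positions of $Z^-$ and $Z^+$. If $\delta\notin I$ or $\delta M\notin I$, one of these sets has left $I$, and \eqref{count} gives $N(I)\leq|I|+4L_0-5L_0$.

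Finally suppose $I\supseteq[\delta,\delta M]$, so that $|I|\geq n+9\delta$. We are done unless $|I|<n+2m+\delta$. In that case $m>4\delta$, so $n'\geq\delta$. By \eqref{rigid}, every huge vertex, and every ordinary vertex with $D_v\geq\delta+3$, lies above $I$. An ordinary wide vertex has $D_v\geq\delta+3$ with probability at least $\mu^{-5}/2$. So by Lemma~\ref{mart}(a), very probably at least $\mu^{-5}n'/3\geq4m$ wide vertices lie above $I$. At most $m$ of them are planted, and so $N(I)\leq n+\delta\leq|I|$.
\end{proof}

We now combine these results.

\begin{thm}\label{large}
If $n^{c_0}\leq\delta\leq n^{0.81}$ then $s(G)\leq\lceil K\rceil+10$.
\end{thm}
\begin{proof}
Write $\pi(v)$ for the target of $v$. Provisionally give the planted vertices distinct values from those reserved for them.

Move each vertex outside the core to its target, sharing the change equally among the edges specified for it, and apply bipartite rounding to these changes. The labels stay in $[1,M]$. Every unplanted core vertex is now within $\zeta d_v$ of its target, for some $\zeta=\Theta(\mu^3L_1/\delta)=o(\kappa)$.

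Next take the vertices of the remainder in order. Each has at least $d_v/25$ edges of $G^*$ to later vertices or to pieces; move it to its target by changing these equally. By induction no edge changes by more than $50\zeta$, since $25(\zeta+50\zeta/200)\leq50\zeta$. After bipartite rounding the changes are integers of modulus at most $\kappa$. Every vertex outside the pieces is now at its target, and no edge of $G^*$ within a piece has been changed.

For a piece $P$ of volume $V$, put
\[\varepsilon_P=\sum_{v\in P^+}\bigl(\pi(v)-S_v\bigr)-\sum_{v\in P^-}\bigl(\pi(v)-S_v\bigr)\,.\]
Each unplanted vertex contributes $O(\zeta d_v)$. The $O(\ell)$ planted ones contribute $O(Ld_v/\delta)$ each, which is negligible by Lemma~\ref{pieces}(i). So $|\varepsilon_P|=O(\mu^{-18}LV/\delta)$. We alter the targets to make $\varepsilon_P=0$.

Suppose $P$ is wide. Start each planted vertex at the reserved value which makes $\varepsilon_P$ smaller. Switching some of them then increases $\varepsilon_P$ by any chosen integer in $[0,2^J)$. An unplanted marked vertex may take the target of either of its phantoms, which changes $\varepsilon_P$ by $(1+o(1))Ld_v/\delta$ in whichever direction we wish. For those with $d_v\leq d^*$, each such step is smaller than $2^J$, and together they amount to $\Omega(\mu^{-8}LV/\delta)$. So we can bring $\varepsilon_P$ into $(-2^J,0]$, and then to $0$.

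For narrow pieces, first make every $\varepsilon_P$ even. This prescribes the parity of the difference between the two values of each parity pair. Within a block, pairs needing an odd difference take consecutive values. The others are placed two at a time on $\{y,y+2\}$ and $\{y+1,y+3\}$. At most one value is left unused, so the block is long enough.

Now start each other planted pair with the smaller value on $P^+$. Exchanging values within some of these pairs increases $\varepsilon_P$ by any chosen even integer in $[0,2^{J+1})$. Exchanging the targets of a pair from Lemma~\ref{pairs} with $\tau=\pm L$ changes $\varepsilon_P$ by an even amount, of modulus between $L$ and $4L$ and with sign opposite to $\tau$. In each direction these changes total $\Omega(\mu^{-15}LV/\delta)$. So we can bring $\varepsilon_P$ into $(-2^{J+1},0]$, and then to $0$.

The targets are still distinct, and each vertex of a piece has
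\[|\pi(v)-S_v|=O(Ld_v/\delta)\leq\phi\kappa d_v\,.\]
Orient the edges of $G^*$ within $P$ from $P^+$ to $P^-$. We seek a flow with values in $[-\kappa,\kappa]$, and with net outflow $\pi(v)-S_v$ at $v\in P^+$ and $S_v-\pi(v)$ at $v\in P^-$. These demands add to $\varepsilon_P=0$, and by Lemma~\ref{pieces}(i) the net demand across each cut is at most its capacity. Hence an integer flow exists. Adding it to the labels puts every vertex at its target.
\end{proof}

\section{Main results}\label{sec:main}
We can now deduce Conjecture~\ref{conj}.

\begin{thm}\label{main}
There is an absolute constant $C$ such that every graph $G$ with $n$ vertices, minimum degree $\delta\geq1$ and no isolated edge satisfies $s(G)\leq n/\delta+C$.
\end{thm}
\begin{proof}
The bound $s(G)\leq n$ from \cite{AT,Nie} deals with $\delta=1$ and with bounded $n$. The theorem of Przyby\l o and Wei \cite{PW1}, with $\beta=0.81$, deals with $\delta\geq n^{0.81}$. If $n^{c_0}\leq\delta\leq n^{0.81}$ we apply Theorem~\ref{large}. If $3\leq\delta\leq n^{c_0}$ we apply Theorem~\ref{many} or Theorem~\ref{few} with $b=1$.

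Suppose $\delta=2$, and let the components which are cycles have $n_1$ vertices in total. By \cite{FL} they have an irregular labelling with labels less than $b=\lceil n_1/2\rceil+10$, and so with sums less than $2b$. The rest of the graph has an irregular labelling with labels in $[b,b+(n-n_1)/2+O(1)]$. This follows from Theorem~\ref{many} or Theorem~\ref{few} if $n-n_1$ is large, and from Lemma~\ref{greedy} if not. Its sums are at least $2b$, so the combined labelling is irregular.
\end{proof}

The \emph{total vertex irregularity strength} of Ba\v ca, Jendrol', Miller and Ryan \cite{BJMR} is defined like $s(G)$, except that each vertex also has a label, which is included in its sum. For a $\delta$-regular graph it is at least $(n+\delta)/(\delta+1)$. Applying Theorem~\ref{main} to the graph obtained by adding a vertex adjacent to all others, and reading the labels of the new edges as vertex labels, gives the following.

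\begin{cor}\label{total}
Every graph with $n$ vertices and minimum degree $\delta$ has total vertex irregularity strength at most $n/(\delta+1)+O(1)$.
\end{cor}

\section{Extensions and open problems}
\subsection{The additive constant}
Our proof gives no useful value of $C$. Theorem~\ref{large} has a small constant, but only for large $n$, and the constant in Theorem~\ref{few} is a multiple of $q$. It would be interesting to find the least constant which works for all large graphs. A closely related problem is the conjecture of Alon and Wei \cite{AW} that every graph has a spanning subgraph in which no degree occurs more than $n/(\delta+1)+2$ times. This would give Corollary~\ref{total} with a small explicit constant.

\subsection{Other sets of labels}
Haslegrave \cite{Has} extended the local antimagic theorem to any set of consecutive positive labels. Theorems~\ref{many} and~\ref{few} allow the same freedom. Our proof of Theorem~\ref{large} does not, since a large common addition separates narrow vertices of different degrees, and Lemma~\ref{pairs} then fails. We nevertheless expect that much more is true.
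\begin{con}
There is a constant $C$ such that, if $G$ has $n$ vertices, minimum degree $\delta\geq1$ and no isolated edge, and each edge has a list of at least $n/\delta+C$ positive integers, then some irregular labelling gives every edge a label from its list.
\end{con}
All three of our correction methods use the arithmetic structure of an interval of labels, so this would require a new idea.

\end{document}
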